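\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{eg}{Example}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bU}{\mathbf U}
\newcommand{\bT}{\mathbf T}
\newcommand{\bR}{\mathbf R}
\newcommand{\bN}{\mathbf N}
\newcommand{\bS}{\mathbf S}
\newcommand{\bX}{\mathbf X}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Finite-order elements in linear groups]{The asymptotic density of finite-order elements in linear groups}
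\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be an infinite finitely generated linear group, over an arbitrary field, whose Zariski closure is connected and reductive. We show that, for every finite generating set, the proportion of finite-order elements in the ball of radius $r$ tends to $0$. The same holds for the elements with any prescribed characteristic polynomial. No discreteness, arithmeticity or negative curvature is assumed. The main step is a lower bound for the number of cosets of certain solvable subgroups that an arbitrary finite subset of $\G$ must meet.
\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be an infinite group with a finite generating set $S$. Write $B_S(r)$ for the set of elements of word length at most $r$, and $E_S(r)$ for those among them that have finite order. A subset $Y\subset\G$ is \emph{negligible} if $|Y\cap B_S(r)|/|B_S(r)|\to0$. We are interested in the \emph{asymptotic density} of the finite-order elements,
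\[
\cF(\G,S)=\lim_{r\to\infty}\frac{|E_S(r)|}{|B_S(r)|},
\]
and in whether this limit exists.

Dani \cite{Dani} posed the problem of computing such densities and solved it for virtually nilpotent groups. There the limit exists and is independent of $S$. It is the proportion of elements without eigenvalue $1$ in a finite group of automorphisms of a nilpotent Lie algebra. For general groups no such answer is possible: Goffer, Greenfeld and Olshanskii \cite{GGO} construct a group in which the solutions of $x^n=1$ have density $0$ for one generating set and density $1$ for another.

In the presence of negative curvature, finite-order elements are negligible and much more is known. We refer to Gekhtman, Taylor and Tiozzo \cite{GTT} for hyperbolic groups, to Yang \cite{Y} for actions with contracting elements, and to Choi \cite{Choi} and Ding and Yang \cite{DY} for arbitrary word metrics on mapping class groups and acylindrically hyperbolic groups. Cantrell and Sert \cite{CS} count in balls for linear representations of hyperbolic groups.

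Virtually nilpotent groups are linear, and linear groups are the natural next class to consider. Their generic elements are well understood when they are sampled by a random walk or from the profinite completion \cite{Aoun,LM,LS}. Balls are harder to handle. The uniform measure on a ball is not a convolution power, it need not equidistribute in finite quotients, and it can concentrate on a subgroup of infinite index. For products of higher rank lattices, even the existence of a growth gap for subgroups depends on the generating set \cite{SY}. We know of no published result on $\cF(\G,S)$ for arbitrary $S$ in groups such as $\Sp_4(\Z)$, $\SL_2(\Z[1/p])$ or $\SL_3(\mathbb F_q[x])$.

\subsection{Linear groups}
Our main result is the following.

\begin{thm}\label{main}
Let $\G$ be an infinite finitely generated subgroup of $\GL_d$ over any field. Suppose that the Zariski closure of $\G$ is connected and reductive. Then for every finite generating set $S$, the limit $\cF(\G,S)$ exists and equals $0$.
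\end{thm}

It follows that $\cF(\G,S)=0$ for every lattice in a connected non-compact semisimple Lie group with finite centre (Corollary \ref{lattices}).

For the rest of the introduction, $\G$ is an infinite finitely generated linear group, and $\bG$ is the identity component of its Zariski closure. We assume that $\bG$ is reductive, and we fix any finite generating set $S$. Theorem \ref{main} is a consequence of a statement that allows the closure to be disconnected.

\begin{thm}\label{charpoly}
Let $f$ be a polynomial. The set of elements of $\G$ that have characteristic polynomial $f$ and induce an inner automorphism of $\bG$ is negligible.
\end{thm}

An inner automorphism has eigenvalue $1$ on the Lie algebra of $\bG$. So Theorem \ref{charpoly} is a counterpart of the fact, proved in \cite{Dani}, that cosets with eigenvalue $1$ contribute nothing to $\cF(\G,S)$.

The proof is organised around a class of solvable subgroups.

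\begin{defn}\label{narrow}
A closed connected subgroup $\bR$ of $\bG$ is \emph{narrow} if it lies in a Borel subgroup $\bB$, with unipotent radical $\bU$, such that $\bR$ does not contain all the $\bU$-conjugates of any non-trivial torus. A subgroup of $\G$ is \emph{narrow} if the identity component of its Zariski closure is narrow.
\end{defn}

Unipotent subgroups are narrow, while $\bB$ itself is not. The next theorem makes no reference to a word metric.

\begin{thm}\label{cosets}
Let $H$ be a narrow subgroup of $\G$. There are a finite set $F\subset\G$ and a constant $C$ with the following property. For every $y\in\G$ and every finite set $X\subset\G$, there is $t\in F$ such that $ytX$ meets at least $|X|/C$ of the cosets $Hg$.
\end{thm}

We combine this with a counting argument to restrict the algebraic sets that can have positive density.

\begin{thm}\label{closed}
If a Zariski closed subset of $\G$ is not negligible, then it contains a coset $aH$ of a subgroup $H$ that is not narrow.
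\end{thm}

We do not obtain a rate of convergence. We also do not treat elements acting on $\bG$ by outer automorphisms, or groups with non-reductive closure. Section \ref{examples} shows that positive density can occur once these are allowed.

Section \ref{background} fixes notation. In Section \ref{constant} we show that a subgroup is narrow if the characteristic polynomial is constant on one of its cosets. Sections \ref{flag}--\ref{counting} prove Theorem \ref{cosets}. The idea is that two elements of one coset, both in general position, differ by a matrix that is bounded for most absolute values, and there are only finitely many such matrices. The other three theorems are proved in Section \ref{finish}. Section \ref{extensions} deals with finite kernels and lattices, and Section \ref{examples} contains examples and questions.

\section{Definitions and basic facts}\label{background}

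\subsection{Balls}
We write $B(r)=B_S(r)$ and $\beta(r)=|B(r)|$. For integers $0\le k\le r$ we have $B(r)=B(r-k)B(k)$. In particular $\beta(r)\le\beta(r-k)\beta(k)$.

\subsection{Linear groups}
From now on $\G\le\GL_d$ is infinite and finitely generated. Let $A$ be the finitely generated ring generated by the entries of its elements. Let $K$ be the fraction field of $A$, and let $\K$ be an algebraic closure of $K$. Algebraic groups and varieties are taken over $\K$ and identified with their $\K$-points. The Zariski topology on $\G$ is Noetherian and invariant under translations.

We assume until Section \ref{extensions} that the identity component $\bG$ of the closure of $\G$ is reductive. The subgroup $\G_0=\G\cap\bG$ is normal of finite index in $\G$, and it is dense in $\bG$.

\begin{lem}\label{finitely}
The elements of $\G$ whose eigenvalues are all roots of unity have only finitely many characteristic polynomials.
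\end{lem}

\begin{proof}
The elements of $K$ that are algebraic over the prime field form a finite extension $k_0$ of it. The characteristic polynomials in question have coefficients in $k_0$, and only finitely many roots of unity have degree at most $d$ over $k_0$.
\end{proof}

\subsection{The flag variety}
The following facts can be found in \cite{Borel,J}. Let $\bB=\bU\rtimes\bT$ be a Borel subgroup of $\bG$, with $\bT$ a maximal torus, and let $\bX=\bG/\bB$. The base point is the only point of $\bX$ fixed by $\bB$. There is an open $\bB$-orbit $\Omega\subset\bX$. It contains a point $\eta_0$ fixed by $\bT$, and $u\mapsto u\eta_0$ is an isomorphism from $\bU$ to $\Omega$.

The variety $\bX$ carries a very ample $\bG$-linearised line bundle $L$. This bundle has a section that is an eigenvector for $\bB$ and vanishes exactly on $\bX\setminus\Omega$.

A closed connected subgroup $\bR$ of $\bB$ has the form $\bN\rtimes\bS$, where $\bN=\bR\cap\bU$ and $\bS$ is a torus. Its characters are those of $\bS$. The eigenvalues of the elements of $\bR$ on $\K^d$ are given by $d$ such characters.

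\section{Cosets with constant characteristic polynomial}\label{constant}

The aim of this section is to prove the following.

\begin{prop}\label{isnarrow}
Let $\bR$ be a closed connected subgroup of $\bG$, and let $a\in\bG$. If the characteristic polynomial is constant on $a\bR$, then $\bR$ is narrow.
\end{prop}

We first show that $\bR$ is solvable. This uses a part of Borel's description of the cohomology of a connected group \cite{Borel53}. For its $\ell$-adic form, with $\ell$ a prime invertible in $\K$, see \cite[Sommes trig., \S8.2]{De}. We ignore Tate twists.

\begin{thm}[Borel]\label{transgression}
Let $\mathbf H$ be a connected linear algebraic group. Let $I_j$ be the space of Weyl-invariant forms of degree $j$ on the $\Q_\ell$-span of the cocharacters of a maximal torus. There is a linear map $I_2\to H^3(\mathbf H,\Q_\ell)$, compatible with homomorphisms of algebraic groups, whose kernel is spanned by the products of two elements of $I_1$.
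\end{thm}

Over $\mathbb C$, the consequence we need amounts to the familiar fact that a non-trivial representation of $\mathrm{SU}(2)$ is non-zero on $\pi_3$.

\begin{lem}\label{solvable}
Let $\bR$ be a closed connected subgroup of $\GL_d$, and let $a\in\GL_d$. If the characteristic polynomial is constant on $a\bR$, then $\bR$ is solvable.
\end{lem}

\begin{proof}
Let $D$ be the set of $\tau\in\K$ such that $1-\tau+\tau\zeta\ne0$ for every eigenvalue $\zeta$ of $a$. This is a connected open subset of the affine line containing $0$ and $1$. By hypothesis, the formula
\[
\Phi(\tau,h)=a^{-1}\bigl((1-\tau)I+\tau ah\bigr)
\]
defines a morphism $D\times\bR\to\GL_d$. Now $\Phi(0,\cdot)$ is constant and $\Phi(1,\cdot)$ is the inclusion $\iota$ of $\bR$. By the K\"unneth formula they induce the same map on cohomology. Hence $\iota^*$ vanishes on $H^3(\GL_d,\Q_\ell)$.

Suppose that $\bR$ is not solvable. Then its reductive quotient has a coroot, which we view as a cocharacter of a maximal torus of $\bR$. Weyl-invariant linear forms vanish on this coroot. The quadratic form $\sum x_i^2$ for $\GL_d$ takes a positive integer value on it. By Theorem \ref{transgression}, the corresponding class in $H^3(\GL_d,\Q_\ell)$ has non-zero image under $\iota^*$. This is a contradiction.
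\end{proof}

\begin{proof}[Proof of Proposition \ref{isnarrow}]
By Lemma \ref{solvable}, $\bR$ lies in a Borel subgroup $\bB$. Suppose that $\bR$ contains all $\bU$-conjugates of a non-trivial torus $\bS_0$. Choose the maximal torus $\bT$ of $\bB$ to contain $\bS_0$. Choose a cocharacter $\mu$ of $\bS_0$ whose largest weight on $\K^d$ is positive, and let $m$ be the multiplicity of that weight.

The largest $\mu$-weight $j$ on $\bigwedge^m\K^d$ is positive, and its weight space is a line $\K v$. Let $\varphi$ be the linear form with $\varphi(v)=1$ that vanishes on the other $\mu$-weight spaces. Both $v$ and $\varphi$ are eigenvectors for $\bT$. For $u\in\bU$, the vector $uv-v$ is a sum of $\bT$-weight vectors whose weights differ from that of $v$. Hence $\varphi(uv)=1$.

For $u_1,u_2\in\bU$, the trace on $\bigwedge^m\K^d$ of
\[
a\cdot u_1\mu(s_1)u_1^{-1}\cdot u_2\mu(s_2)u_2^{-1}
\]
is a Laurent polynomial in $s_1,s_2$. It is constant, since up to sign it is a coefficient of the characteristic polynomial of an element of $a\bR$. Its coefficient of $s_1^js_2^j$ is
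\[
\varphi(u_2^{-1}au_1v)\,\varphi(u_1^{-1}u_2v)=\varphi(u_2^{-1}au_1v).
\]
Therefore $a$ belongs to the set
\[
Z=\{g\in\bG\mid\varphi(ugu'v)=0\text{ for all }u,u'\in\bU\}.
\]
This set is closed, and it is invariant under left and right multiplication by $\bB$. So $Z/\bB$ is a non-empty closed $\bB$-invariant subset of $\bX$. By the Borel fixed point theorem it contains the base point, that is, $1\in Z$. This contradicts $\varphi(v)=1$.
\end{proof}

\section{Coordinates on the flag variety}\label{flag}

In this section $\bR$ is a non-trivial narrow subgroup of $\bG$, and $\bB$ is as in Definition \ref{narrow}. We write $\bR=\bN\rtimes\bS$ and choose $\bT$ to contain $\bS$.

\subsection{Eigenvectors of a narrow group}

\begin{lem}\label{eigen}
There are a finite-dimensional $\bG$-module $V$, an equivariant embedding $\bX\subset\mathbb P(V)$ whose image spans $V$, and non-zero linear forms $\varphi_0,\dots,\varphi_m$ on $V$, with the following properties.
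\begin{enumerate}
\item There are characters $\chi_j$ of $\bR$ with $\varphi_j\circ h=\chi_j(h)\varphi_j$ for all $h\in\bR$.
\item The characters $\chi_j\chi_0^{-1}$ generate a subgroup of finite index in the character group of $\bR$.
\item The form $\varphi_0$ is an eigenvector for $\bB$ and vanishes on $\bX$ exactly off $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma_0$ be the $\bB$-eigensection of $L$. For each $n$, the space $H^0(\bX,L^n)^{\bN}$ is spanned by eigenvectors $\sigma$ of $\bR$. Let $\Lambda$ be the group generated by the characters of all the resulting rational functions $\sigma/\sigma_0^n$.

Suppose that $\Lambda$ has infinite index. Then it vanishes on a non-trivial subtorus $\bS_0$ of $\bS$, and $\bS_0$ acts by scalars on each $H^0(\bX,L^n)^{\bN}$. Let $f$ be an $\bN$-invariant rational function on $\bX$. The sections $\sigma$ of $L^n$ for which $f\sigma$ is regular form an $\bN$-module, which is non-zero for large $n$. As $\bN$ is unipotent, this module has a non-zero fixed vector. So $f$ is a quotient of two elements of $H^0(\bX,L^n)^{\bN}$, and it is fixed by $\bS_0$.

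Identify $\Omega$ with $\bU$, on which $\bS$ then acts by conjugation. We have shown that $\bS_0$ acts trivially on the function field of $\bN\backslash\bU$, and hence on $\bN\backslash\bU$ itself. Thus $sus^{-1}\in\bN u$ for all $s\in\bS_0$ and $u\in\bU$. This gives $us^{-1}u^{-1}\in s^{-1}\bN\subset\bR$, contrary to narrowness.

So $\Lambda$ has finite index. Choose finitely many eigensections that generate it. After multiplying them by powers of $\sigma_0$, we may assume that they are sections $\varphi_1,\dots,\varphi_m$ of one bundle $L^n$. Take $V=H^0(\bX,L^n)^*$ and $\varphi_0=\sigma_0^n$.
\end{proof}

Let $\widehat\bX\subset V$ be the cone over $\bX$. Fix bases of $V$ and $\K^d$. Given an absolute value on $\K$, the norm of a vector, a linear form or a matrix will mean the largest absolute value of its coordinates.

\subsection{Bounding an element of a Borel subgroup}
For $\xi=g\bB\in\bX$, put $\bB_\xi=g\bB g^{-1}$ and $\psi_\xi=\varphi_0\circ g^{-1}$. The form $\psi_\xi$ is well defined up to a scalar. If $\eta=[w]\in\bX$ and $\psi_\xi(w)\ne0$, we say that $\eta$ is \emph{opposite} to $\xi$, and we set
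\[
\pi(\xi,\eta)=\frac{w\otimes\psi_\xi}{\psi_\xi(w)}\in\End(V).
\]

\begin{lem}\label{bounded}
Fix an absolute value on $\K$. For every $C_1>1$ there is $C_2$ with the following property. Let $\eta$ be opposite to $\xi$, and let $u\in\bB_\xi$. Suppose that $\pi(\xi,\eta)$ and $\pi(\xi,u\eta)$ have norm at most $C_1$, and that the eigenvalues of $u$ on $\K^d$ have absolute value in $[1/C_1,C_1]$. Then the entries of $u\in\GL_d$ have absolute value at most $C_2$.
\end{lem}

\begin{proof}
Let $\mathcal Y$ be the variety of triples $(u,\xi,\eta)$ with $u\in\bB_\xi$ and $\eta$ opposite to $\xi$. Let $\mathcal O\subset\bX^3$ consist of the triples $(\xi,\eta,\eta')$ with $\eta$ and $\eta'$ opposite to $\xi$. Write $\bar u\in\bT$ for the image of $u$ in the quotient of $\bB_\xi$ by its unipotent radical. The map
\[
\mathcal Y\to\mathcal O\times\bT,\qquad(u,\xi,\eta)\mapsto(\xi,\eta,u\eta,\bar u)
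\]
is an isomorphism. Indeed, it is an equivariant map of homogeneous bundles over the variety $\bG/\bT$ of opposite pairs. On the fibre over the base point it is the isomorphism $\bB\to\Omega\times\bT$ given by $u\mapsto(u\eta_0,\bar u)$.

The map $\mathcal O\to\End(V)^2$ given by $\pi(\xi,\eta)$ and $\pi(\xi,\eta')$ is proper. This is because it is the restriction of a morphism $\bX^3\to\mathbb P(\End V)^2$ to the preimage of the affine chart on which both traces are non-zero. The characteristic polynomial defines a finite map $\bT\to\K^{d-1}\times\K^\times$.

We thus obtain a proper map from $\mathcal Y$ to an affine variety. Every regular function on $\mathcal Y$, and in particular every entry of $u$, is integral over the coordinate ring of that variety. The hypotheses bound the coefficients of the corresponding monic equations, and so they bound the entries of $u$.
\end{proof}

\subsection{General position}
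Let $M$ be the dimension of the space of functions on $\bG$ spanned by the matrix coefficients of $V$. The use of a fixed finite set to restore general position is in the spirit of Abels, Margulis and Soifer \cite{AMS}.

\begin{lem}\label{generic}
There are arbitrarily large finite sets $F\subset\G_0$ with the following property. For each absolute value on $\K$ there is $c>0$ such that, for all $\psi\in V^*$ and $w\in\widehat\bX$, the inequality
\[
|\psi(tw)|\ge c\,\|\psi\|\,\|w\|
\]
holds for all but at most $M-1$ elements $t\in F$.
\end{lem}

\begin{proof}
Each element of $\bG$ defines, by evaluation, a linear form on the space of matrix coefficients. A proper subspace of the dual space pulls back to a proper closed subset of $\bG$. Since $\bG$ is irreducible and $\G_0$ is dense, we can choose the elements of $F$ one at a time so that any $M$ of them give linearly independent forms.

Let $F'\subset F$ have $M$ elements. If $\psi\ne0$ and $0\ne w\in\widehat\bX$, then $g\mapsto\psi(gw)$ is a non-zero matrix coefficient, because the orbit of $w$ spans $V$. So it does not vanish identically on $F'$. By the Nullstellensatz, there is $q\ge1$ such that for all coordinates $\psi_i$ of $\psi$ and $w_j$ of $w$ we have an identity
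\[
(\psi_iw_j)^q=\sum_{t\in F'}P_{i,j,t}(\psi,w)\,\psi(tw)\qquad\text{on }V^*\times\widehat\bX.
\]
Here the polynomials $P_{i,j,t}$ can be taken bihomogeneous of bidegree $(q-1,q-1)$. Choosing the largest coordinates gives $\max_{t\in F'}|\psi(tw)|\ge c\|\psi\|\|w\|$. The same $c>0$ can be used for all the finitely many sets $F'$.
\end{proof}

\section{Absolute values on finitely generated fields}\label{places}

If $K$ is a number field, finitely many absolute values suffice to make $A$ discrete. In general we use the following substitute. It is a variant of the discrete embeddability theorem of Guentner, Higson and Weinberger \cite{GHW}.

\begin{lem}\label{northcott}
There are an integer $e$, a finite set $\Sigma_0$ of absolute values on $\K$, and sets $\Sigma_1,\Sigma_2,\dots$ of at most $e$ absolute values each, with the following property. For every $C_0$ there is $N_0\ge1$ such that, for every $C'$ and every set $I$ of $N_0$ positive integers, only finitely many $a\in A$ satisfy
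\[
|a|_v\le C_0\ \ (v\in\Sigma_0),\qquad |a|_v\le C'\ \ (v\in\Sigma_i,\ i\in I).
\]
\end{lem}

\begin{proof}
Let $Z$ be the prime ring of $K$, and let $x=(x_1,\dots,x_s)$ be a transcendence basis of $K$. Let $K_0$ be the fraction field of $Z[x]$, and put $e=[K:K_0]$. Choose $0\ne h\in Z[x]$ such that the elements of $A$ are integral over $A_0=Z[x][1/h]$. Their minimal polynomials over $K_0$ then have coefficients in $A_0$.

An absolute value $w$ on $K_0$ has at most $e$ extensions to $K$. Extend each of these to $\K$ in one way, and call the resulting set $\Sigma(w)$. A bound for $a$ at all the members of $\Sigma(w)$ gives a bound at $w$ for the coefficients of its minimal polynomial.

Let $\Sigma_0$ be the union of the sets $\Sigma(w)$, where $w$ runs over $2^{\deg}$ and the absolute values $2^{-\mathrm{ord}_q}$ for the irreducible factors $q$ of $h$ in $Z[x]$. If $a$ is bounded by $C_0$ on $\Sigma_0$, then each coefficient of its minimal polynomial has the form $P/h^D$, where $P\in Z[x]$ has degree at most $D'$. Here $D$ and $D'$ depend only on $C_0$. In positive characteristic this leaves finitely many possibilities, and we take the remaining sets $\Sigma_i$ to be empty.

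In characteristic zero, choose points $z_1,z_2,\ldots\in\mathbb C^s$ whose coordinates, taken all together, are algebraically independent over $\Q$. Let $w_i$ be the archimedean absolute value on $K_0$ given by evaluation at $z_i$, and put $\Sigma_i=\Sigma(w_i)$. Let $N_0$ be the dimension of the space of complex polynomials in $x$ of degree at most $D'$. By algebraic independence, evaluation at any $N_0$ of the points $z_i$ is injective on this space. So bounds at $\Sigma_i$ for $i\in I$ give a bound on the integer coefficients of each $P$. Again only finitely many minimal polynomials are possible.
\end{proof}

\section{Counting cosets}\label{counting}

We now prove Theorem \ref{cosets}. For most of the section, $\bR$ is a non-trivial narrow subgroup of $\bG$, and we keep the notation of Sections \ref{flag} and \ref{places}. Put $b=(m+1)(M-1)$. Choose a set $F$ as in Lemma \ref{generic} with
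\begin{equation}\label{sizeF}
|F|>b\,(|\Sigma_0|+3e).
\end{equation}
Choose also a basis $w_1,\dots,w_n$ of $V$ consisting of vectors in $\widehat\bX$. Given an absolute value, define
\[
\|g\|=\max_i\|gw_i\|,\qquad\|\psi g\|=\max_i|\psi(gw_i)|\qquad(g\in\bG,\ \psi\in V^*).
\]

Fix $y\in\G_0$ and put $\psi_j=\varphi_j\circ y$. For $u\in y^{-1}\bR y$ we have $\psi_j\circ u=\chi_j(yuy^{-1})\psi_j$.

\begin{defn}
Let $v$ be an absolute value on $\K$, with the constant $c$ of Lemma \ref{generic}, and let $t\in F$. An element $x\in\G_0$ is \emph{$t$-good at $v$} if
\[
\|\psi_jtx\|\ge c\,\|\psi_j\|\,\|x\|\qquad\text{for }0\le j\le m.
\]
\end{defn}

Apply Lemma \ref{generic} to the longest of the vectors $xw_i$. It shows that, for given $x$ and $v$, there are at most $b$ elements $t\in F$ for which $x$ is not $t$-good at $v$.

\begin{prop}\label{local}
For each absolute value $v$ there is a constant $C_v$, independent of $y$, with the following property. Suppose that $x$ and $x'$ are both $t$-good at $v$, and that $tx'=utx$ with $u\in y^{-1}\bR y$. Then the entries of $u$ have absolute value at most $C_v$.
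\end{prop}

\begin{proof}
We write $\asymp$ for equality up to a bounded factor, where the bound may depend on $v$, $F$ and the data of Lemma \ref{eigen}, but not on $y$, $x$ or $x'$. Put $g=tx$, $g'=tx'=ug$ and $h=yuy^{-1}\in\bR$. Since $F$ is finite, goodness gives
\[
\|\psi_jg\|\asymp\|\psi_j\|\,\|g\|,\qquad\|\psi_jg'\|\asymp\|\psi_j\|\,\|g'\|.
\]
Also $\|\psi_jg'\|=|\chi_j(h)|\,\|\psi_jg\|$. Therefore
\begin{equation}\label{ratio}
|\chi_j(h)|\asymp\|g'\|/\|g\|\qquad(0\le j\le m).
\end{equation}
In particular $|\chi_j\chi_0^{-1}(h)|\asymp1$ for all $j$. By Lemma \ref{eigen}(2), we get $|\chi(h)|\asymp1$ for each fixed character $\chi$ of $\bR$. Apply this to the $d$ characters that give the eigenvalues of $h$, and to $\chi_0$. We find that the eigenvalues of $u$ have absolute value $\asymp1$, and by \eqref{ratio} that $\|g'\|\asymp\|g\|$.

Choose $i$ with $|\psi_0(gw_i)|=\|\psi_0g\|$. Put $w=gw_i$ and $w'=uw=g'w_i$. Then $\|w\|\le\|g\|$ and $\|w'\|\le\|g'\|$, while
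\[
|\psi_0(w)|\asymp\|\psi_0\|\,\|g\|,\qquad
|\psi_0(w')|=|\chi_0(h)|\,|\psi_0(w)|\asymp\|\psi_0\|\,\|g'\|.
\]
Let $\xi=y^{-1}\bB$ and $\eta=[w]$, so that $\psi_\xi=\psi_0$ and $u\in\bB_\xi$. These estimates show that $\pi(\xi,\eta)$ and $\pi(\xi,u\eta)$ have bounded norm. Lemma \ref{bounded} now bounds the entries of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cosets}]
The theorem is trivial for finite $H$. So we may assume that the identity component $\bR$ of the closure of $H$ is non-trivial.

Suppose first that $H\subset\bR$, $y\in\G_0$ and $X\subset\G_0$. Let $C_0=\max_{v\in\Sigma_0}C_v$, let $N_0$ be given by Lemma \ref{northcott}, and put $N=3N_0$. Let $C'$ be an upper bound for the constants $C_v$ with $v\in\Sigma_1\cup\dots\cup\Sigma_N$. Let $E$ be the set of elements of $\G$ whose entries are bounded by $C_0$ on $\Sigma_0$, and by $C'$ on $\Sigma_i$ for at least $N_0$ indices $i\in\{1,\dots,N\}$. By Lemma \ref{northcott}, $E$ is finite. It does not depend on $y$ or $X$.

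Let $x\in X$. For at most $b|\Sigma_0|$ elements $t\in F$, the element $x$ fails to be $t$-good at some member of $\Sigma_0$. There are at most $Neb$ pairs $(t,i)$, with $1\le i\le N$, for which $x$ fails to be $t$-good at some member of $\Sigma_i$. So at most $3eb$ elements $t$ occur in more than $N_0$ such pairs. By \eqref{sizeF}, we can therefore assign to $x$ an element $t\in F$ such that $x$ is $t$-good throughout $\Sigma_0$, and throughout $\Sigma_i$ for at least $2N_0$ of the indices $1\le i\le N$.

Some $t$ is assigned to all the elements of a subset $X'\subset X$ with $|X'|\ge|X|/|F|$. Suppose that $x,x'\in X'$ and $Hytx=Hytx'$. Then $tx'=utx$ with $u\in y^{-1}Hy$. The sets of indices belonging to $x$ and $x'$ have at least $N_0$ members in common, so $u\in E$ by Proposition \ref{local}. Hence each coset of $H$ contains at most $|E|$ elements of $ytX'$. Thus $ytX$ meets at least $|X|/(|F|\,|E|)$ cosets.

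For the general case, put $H_0=H\cap\bR$, which has finite index in $H$. Let $\gamma_1,\dots,\gamma_q$ be coset representatives for $\G_0$ in $\G$. Each group $\gamma_i^{-1}\bR\gamma_i$ is narrow, so the first case applies to each $H_i=\gamma_i^{-1}H_0\gamma_i$. Take the union of the resulting sets $F$ and the largest of the resulting constants.

Given $y$ and $X$, write $y=\gamma_iy_0$ with $y_0\in\G_0$. Choose $j$ such that $X_0=X\gamma_j^{-1}\cap\G_0$ has at least $|X|/q$ elements. The number of $H_0$-cosets met by $ytX_0\gamma_j\subset ytX$ equals the number of $H_i$-cosets met by $y_0tX_0$. The theorem follows, with the constant multiplied by $q\,[H:H_0]$.
\end{proof}

\section{Finishing the proof}\label{finish}

As in the usual proof of Furstenberg's lemma on stationary and invariant measures (compare \cite{Fu}), we begin with a minimal closed set of positive measure. We cut the last $k$ letters off its elements and attach all words of length $k$ instead. This produces almost disjoint translates that fill a fixed proportion of a slightly larger ball. The proportion does not depend on $k$, and different values of $k$ can be used simultaneously.

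\begin{proof}[Proof of Theorem \ref{closed}]
Let $Y\subset\G$ be closed and not negligible. Choose a non-principal ultrafilter $\omega$ on the positive integers such that the finitely additive measure
\[
\nu(Z)=\lim_{r\to\omega}\frac{|Z\cap B(r)|}{\beta(r)}\qquad(Z\subset\G)
\]
satisfies $\nu(Y)>0$. Since the topology is Noetherian, there is a minimal closed subset $W\subset Y$ with $\epsilon=\nu(W)>0$. Put
\[
H=\{h\in\G\mid Wh=W\}.
\]
Then $aH\subset Y$ for every $a\in W$, so it suffices to show that $H$ is not narrow.

If $W\subset Wh$, then the descending chain of closed sets $Wh^{-n}$ stabilises, and so $h\in H$. Hence $W\cap Wh$ is a proper closed subset of $W$ whenever $h\notin H$. By minimality,
\begin{equation}\label{null}
\nu(W\cap Wh)=0\qquad(h\notin H).
\end{equation}

Suppose that $H$ is narrow. Let $F$ and $C$ be given by Theorem \ref{cosets}, and choose $\ell$ with $F\subset B(\ell)$. Fix a positive integer $J$. As $\G$ is infinite, we can choose integers $k_1<\dots<k_J$ with
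\begin{equation}\label{lacunary}
\beta(k_i)\ge2C\sum_{j<i}\beta(k_j).
\end{equation}
For $r\ge k_i$, the ball $B(r)$ is the union of the sets $B(r-k_i)y$ with $y\in B(k_i)$. So there is $y_i\in B(k_i)$ such that the sets
\[
X_i(r)=W\cap B(r-k_i)y_i\subset W\cap B(r)
\]
satisfy
\begin{equation}\label{prefix}
\lim_{r\to\omega}\frac{|X_i(r)|}{\beta(r)}\ge\frac{\epsilon}{\beta(k_i)}.
\end{equation}

By Theorem \ref{cosets}, there is $t_i\in F$ such that $y_i^{-1}t_iB(k_i)$ meets at least $\beta(k_i)/C$ cosets $Hg$. By \eqref{lacunary}, at most half of these are met by the corresponding sets for smaller indices. We can thus choose disjoint sets
\[
D_i\subset y_i^{-1}t_iB(k_i),\qquad|D_i|\ge\frac{\beta(k_i)}{2C},
\]
such that the elements of $D_1\cup\dots\cup D_J$ lie in pairwise different cosets $Hg$. These sets do not depend on $r$.

For $g\in D_i$ we have
\[
X_i(r)g\subset B(r-k_i)\,t_i\,B(k_i)\subset B(r+\ell).
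\]
If $g\in D_i$ and $g'\in D_j$ are distinct, then $g'g^{-1}\notin H$ and
\[
|X_i(r)g\cap X_j(r)g'|\le|W\cap Wg'g^{-1}\cap B(r)|.
\]
By \eqref{null}, the right-hand side is $o(\beta(r))$ along $\omega$. Only a fixed finite number of pairs $g,g'$ occur. Therefore \eqref{prefix} gives
\[
\beta(\ell)\ \ge\ \lim_{r\to\omega}\frac{\beta(r+\ell)}{\beta(r)}\ \ge\ \sum_{i=1}^J|D_i|\,\frac{\epsilon}{\beta(k_i)}\ \ge\ \frac{J\epsilon}{2C}.
\]
This is false for large $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{charpoly}]
The elements of $\G$ that induce inner automorphisms of $\bG$ form a union of cosets of $\G_0$. So the set $Y$ in the statement is closed. Suppose that $aH\subset Y$, and let $\bR$ be the identity component of the closure of $H$. Then every element of $a\bR$ has characteristic polynomial $f$.

Write $a=gz$, where $g\in\bG$ and $z$ centralises $\bG$. For $h\in\bR$, the matrix $gh$ is the product of the commuting matrices $ah$ and $z^{-1}$. Its eigenvalues therefore lie in a fixed finite set. Since $\bR$ is connected, the characteristic polynomial is constant on $g\bR$. By Proposition \ref{isnarrow}, $H$ is narrow. Theorem \ref{closed} now shows that $Y$ is negligible.
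\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $\G\subset\bG$, so every element induces an inner automorphism. By Lemma \ref{finitely}, the finite-order elements have only finitely many characteristic polynomials. Apply Theorem \ref{charpoly} to each of them.
\end{proof}

The same argument shows that the elements whose eigenvalues are all roots of unity form a negligible set. It applies to any $\G$ that acts on $\bG$ by inner automorphisms.

\section{Finite kernels and lattices}\label{extensions}

Let $Q$ be a finite normal subgroup of a finitely generated group $\G$, and let $\bar S$ be the image of $S$ in $\G/Q$. Then
\[
|E_S(r)|\le|Q|\,|E_{\bar S}(r)|\qquad\text{and}\qquad|B_S(r)|\ge|B_{\bar S}(r)|.
\]
So $\cF(\G/Q,\bar S)=0$ implies $\cF(\G,S)=0$.

\begin{cor}\label{lattices}
In each of the following cases, $\cF(\G,S)=0$ for every finite generating set $S$.
\begin{enumerate}
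\item $\G$ is an infinite finitely generated linear group with connected Zariski closure and no infinite solvable normal subgroup.
\item $\G$ is a lattice in a connected non-compact semisimple Lie group with finite centre.
\end{enumerate}
\end{cor}

\begin{proof}
In case (1), $\G$ meets the solvable radical of its closure in a finite group $Q$. The quotient $\G/Q$ is dense in a connected semisimple algebraic group.

In case (2), divide the Lie group by its maximal compact normal subgroup. The quotient is an adjoint group without compact factors, and $\G$ maps with finite kernel onto a lattice in it. By the Borel density theorem \cite{Fu}, this lattice is Zariski dense in a connected semisimple algebraic group.

In both cases Theorem \ref{main} applies to the quotient.
\end{proof}

\section{Examples}\label{examples}

Theorem \ref{main} applies to the groups named in the introduction. It also applies to groups that are not discrete, such as infinite finitely generated dense subgroups of connected compact Lie groups, and to all finitely generated Zariski dense subgroups of $\SL_d(\Z[x])$ for $d\ge2$.

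\subsection{Nilpotent subgroups}
Theorems \ref{cosets} and \ref{closed} also give information about subgroups, which need not be finitely generated.

\begin{cor}
Suppose that $\G$ is infinite and $\bG$ is semisimple, and let $H$ be a nilpotent subgroup of $\G$. Then $H$ is negligible. Moreover, there is $c>0$ such that $B_S(r)$ meets at least $c\,|B_S(r)|$ cosets of $H$, for every $r$.
\end{cor}

\begin{proof}
A connected nilpotent subgroup $\bR$ of $\bB$ has a unique maximal torus $\bS$. If it contains all $\bU$-conjugates of a torus $\bS_0$, then $[\bS_0,\bU]\subset\bS\cap\bU=1$. So $\bS_0$ is central in $\bG$, and hence trivial. Thus every nilpotent subgroup of $\G$ is narrow.

The first claim follows by applying Theorem \ref{closed} to the closure of $H$ in $\G$, which is a nilpotent group. For the second, take $y=1$ and $X=B(r-\ell)$ in Theorem \ref{cosets}, where $F\subset B(\ell)$, and use $\beta(r-\ell)\ge\beta(r)/\beta(\ell)$.
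\end{proof}

\subsection{Positive density}
The infinite dihedral group embeds in $\GL_2(\Q)$ so that the identity component of its closure is a torus. Its finite-order elements have density $1/2$. So the word ``inner'' cannot be deleted from Theorem \ref{charpoly}.

The next example shows that, without any hypothesis on the closure, containing a non-abelian free group does not force the density to vanish.

\begin{eg}
Let
\[
P=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\Delta=\Z^2\rtimes\langle P,J\rangle.
\]
We have $JPJ^{-1}=P^{-1}$, so $(P^kJ)^2=-I$ for all $k$. The subgroup $\Delta_0=\Z^2\rtimes\langle P\rangle$ has index $4$, and every element of the coset $\Delta_0J$ has order $4$.

Since $\Delta$ has exponential growth, it has a finite generating set whose growth function $\beta_\Delta$ satisfies $\beta_\Delta(r)/4^r\to\infty$. Choose $\ell$ so that the powers of $J$ have length at most $\ell$. One of the four cosets of $\Delta_0$ contains at least a quarter of the ball of radius $r-\ell$. Translating it, we see that $\Delta_0J$ contains at least $\beta_\Delta(r)/(4\beta_\Delta(\ell))$ elements of the ball of radius $r$.

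Let $\G=\Delta\times F_2\le\GL_5(\Z)$, and let $S$ be the union of the chosen generators of $\Delta$ with a free basis of $F_2$. The sequence $\beta_\Delta(r)/4^r$ attains a new maximum for infinitely many $r$. For these $r$,
\[
|B_S(r)|=\beta_\Delta(r)+\sum_{j=1}^r4\cdot3^{j-1}\beta_\Delta(r-j)\le5\,\beta_\Delta(r).
\]
Hence $\limsup_r|E_S(r)|/|B_S(r)|>0$.
\end{eg}

Our method leaves the following questions open.
\begin{itemize}
\item If $\bG$ is semisimple, are the finite-order elements that induce outer automorphisms negligible?
\item Does Theorem \ref{main} hold for every connected Zariski closure, reductive or not?
\item If $\bG$ is simple, can a Borel subgroup meet $\G$ in a set that is not negligible?
\end{itemize}

\end{document}
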